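\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qst}[thm]{Question}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\codim}{codim}
\numberwithin{equation}{section}

\title[Non-vanishing of adjoint linear systems]{The optimal order in the numerical criterion for non-vanishing of adjoint linear systems}
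\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a big $\Q$-divisor on a smooth complex projective variety $X$ of dimension $n$, and let $0<a_1\le\dots\le a_n$ be rational numbers. Suppose that the restricted volume of $L$ is at least $a_1\cdots a_d$ on every $d$-dimensional subvariety through a very general point. We prove that $K_X+\lceil L\rceil$ has a nonzero section if
$$\frac1{a_1}+\dots+\frac1{a_n}\le\frac1{30},$$
and we give a counterexample for every sequence for which this sum is at least $1$. In particular, volumes of size $(Cd\log n)^d$ are enough, where the criterion of Angehrn and Siu requires $(dn)^d$, and the logarithm cannot be removed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

An adjoint line bundle $K_X+L$ on a smooth projective variety of dimension $n$ has sections as soon as $L$ has large degree on the subvarieties through some point. The first polynomial bounds of this kind are due to Angehrn and Siu \cite{AS}. In the form given by Koll\'ar \cite[Theorem 5.8]{Ko}, their theorem says that if $L$ is nef and big, if $L^d\cdot V>c_d^d$ for every $d$-dimensional subvariety $V$ through $x\in X$, and if
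\begin{equation}\label{eq: AS}
\sum_{d=1}^n\frac{d}{c_d}\le 1,
\end{equation}
then $K_X+L$ has a section that does not vanish at $x$. Later improvements, such as \cite{He}, \cite{Hei} and \cite{GL}, are directed at Fujita's conjecture, in which the relevant $c_d$ are of size at least $n$ for every $d$.

If one only asks for a nonzero section, then $x$ may be taken very general, and much less might be needed from subvarieties of small dimension. Projective spaces show that $c_d$ has to grow at least like $d$. So one is led to ask for the smallest $\lambda$, depending on $n$, such that the inequalities
\begin{equation}\label{eq: lambda}
L^d\cdot V\ge(\lambda d)^d
\end{equation}
force non-vanishing. Criterion \eqref{eq: AS} shows that every $\lambda>n$ works. The estimate of Ein, K\"uchle and Lazarsfeld for Seshadri constants at very general points \cite[Theorem 3.1]{EKL} gives the same bound.

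Far better bounds are known in the presence of a group action. For abelian varieties, Jiang \cite{Ji} has shown that isolated non-klt points can be constructed with $\lambda$ independent of $n$. For invariant $\Q$-divisors on toric varieties the question is about lattice points in convex bodies. There it goes back to Kannan and Lov\'asz \cite{KL}, who found a lower bound of order $\log n$. That this is the true order is the subspace flatness conjecture of Dadush \cite{Da}, and Reis and Rothvoss \cite{RR} proved an upper bound of order $\log^3n$ by methods of convex geometry.

\smallskip

Here we answer the question, up to an absolute constant, for arbitrary varieties and arbitrary big $\Q$-divisors. The degree $L^d\cdot V$ is replaced by the restricted volume $\vol_{X|V}(L)$, with which it agrees when $L$ is nef (\S\ref{ssec: volume}). We write
$$v_d(L)\ge v$$
if there is a countable union $\cB$ of proper closed subsets of $X$ such that $\vol_{X|V}(L)\ge v$ for every $d$-dimensional subvariety $V\not\subseteq\cB$.

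Our first result removes the factor $d$ from \eqref{eq: AS}.

\begin{thm}\label{thm: main}
Let $X$ be a smooth projective variety of dimension $n\ge1$ and let $L$ be a big $\Q$-divisor on $X$. Let $0<c_1\le\dots\le c_n$ be real numbers such that $v_d(L)\ge c_d^d$ for $1\le d\le n$, and let $r\ge1$ be an integer. If
$$\sum_{d=1}^n\frac1{c_d}\le\frac1{4er},$$
then $h^0(X,K_X+\lceil L\rceil)\ge r$.
\end{thm}

When the lower bounds are written as products, the criterion becomes necessary as well as sufficient, apart from the constant.

\begin{thm}\label{thm: sharp}
Let $0<a_1\le\dots\le a_n$ be rational numbers and set $\sigma=\sum_d 1/a_d$. Consider the pairs $(X,L)$, with $X$ smooth projective of dimension $n$ and $L$ a big $\Q$-divisor, such that
$$v_d(L)\ge a_1\cdots a_d\qquad\text{for }1\le d\le n.$$
\begin{enumerate}
\item[(i)] If $\sigma\le1/30$, then $H^0(X,K_X+\lceil L\rceil)\ne0$ for all these pairs.
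\item[(ii)] If $\sigma\ge1$, then $H^0(X,K_X+\lceil L\rceil)=0$ for one of these pairs. One can take $L$ nef, and integral if the $a_d$ are integers.
\end{enumerate}
\end{thm}

This determines the order of growth of the best constant in \eqref{eq: lambda}.

\begin{cor}\label{cor: log}
Let $\lambda_n$ be the infimum of the $\lambda>0$ with the following property: if $L$ is a big $\Q$-divisor on a smooth projective $n$-fold $X$ and $v_d(L)\ge(\lambda d)^d$ for all $d$, then $H^0(X,K_X+\lceil L\rceil)\neq0$. Set $H_n=1+\frac12+\dots+\frac1n$. Then
$$e^{-1}H_n\le\lambda_n\le 4eH_n.$$
\end{cor}

As in \cite{AS}, the proof constructs a decreasing chain of non-klt centres. As in \cite{HM} and \cite{Ta}, we work each time at a general point of the current centre $V$. If $V$ has dimension $d$ and volume $v$, the usual step spends $d/v^{1/d}$ copies of $L$ and may lower the dimension by only one. We show instead that \emph{for some $k\ge1$} the dimension can be lowered by at least $k$ by spending $4ek/v^{1/d}$ copies of $L$ (Proposition \ref{prop: step}). The integer $k$ is read off from the successive minima of the linear system on $V$, in the sense of Ambro and Ito \cite{AI}. A count of monomials forces a large gap between the $k$-th and the $2k$-th minimum for some $k$, and the differentiation argument of \cite{EKL} turns this gap into a large multiplicity along a subvariety of codimension less than $2k$.

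\smallskip

We have not determined the best constants. Moreover, since the point moves during the construction, the argument gives neither freeness at a prescribed point nor separation of tangent vectors.

\begin{qst}
Can the hypothesis $\sigma\le1/30$ in Theorem \ref{thm: sharp} be relaxed to $\sigma<1$? Is the map defined by $|K_X+\lceil L\rceil|$ birational when $\sigma$ is smaller than a suitable absolute constant?
\end{qst}

\section{Preliminary results}\label{sec: prelim}

\subsection{Notation and conventions}
The ground field is $\mathbb C$, and varieties and subvarieties are irreducible. In particular, no variety is a countable union of proper closed subsets. We include $0$ in $\N$, and $e$ is the base of the natural logarithm.

A section of a line bundle on a variety $V$ has \emph{multiplicity at least $\mu$ along} a subvariety $T$ if it vanishes to order at least $\mu$ at all the points of $T$ at which $V$ is smooth. The zero section vanishes to infinite order. For a closed subset $Z\subseteq V$ and $x\in Z$, we write $\codim_xZ$ for the least codimension in $V$ of a component of $Z$ through $x$.

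\subsection{Restricted volumes}\label{ssec: volume}
Let $L$ be a big $\Q$-divisor on a smooth projective variety $X$. We fix a decomposition
\begin{equation}\label{eq: kodaira}
L\sim_\Q A+E,
\end{equation}
with $A$ an ample and $E$ an effective $\Q$-divisor. Let $V\not\subseteq\Supp E$ be a subvariety of dimension $d\ge1$; we allow $V=X$. Denote by $H^0(X|V,mL)$ the image of $H^0(X,mL)$ in $H^0(V,mL|_V)$. As $m$ tends to infinity through sufficiently divisible integers,
\begin{equation}\label{eq: volume}
\dim H^0(X|V,mL)=\vol_{X|V}(L)\,\frac{m^d}{d!}+o(m^d).
\end{equation}
Here $\vol_{X|V}(L)>0$, and $\vol_{X|V}(L)=L^d\cdot V$ if $L$ is nef \cite[\S2]{ELMNP}.

For $m$ large and divisible the sheaf $\mathcal I_V(mA)$ is globally generated. Hence the sections of $mL$ that vanish on $V$ have no common zero outside $V\cup\Supp E$.

\subsection{Non-klt loci}\label{ssec: nklt}
For an effective $\Q$-divisor $D$ on $X$, we denote by $\Nklt(X,D)$ the zero set of its multiplier ideal. We need two standard facts \cite[\S\S9.2 and 9.4]{La}.
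\begin{itemize}
\item[(a)] (Koll\'ar--Bertini.) Let $\Lambda$ be a nonempty linear system on $X$, let $c>0$ be rational, let $N>c$ be an integer, and let $B_1,\dots,B_N\in\Lambda$ be general. Then
$$\Nklt\Bigl(X,D+\frac cN\sum_i B_i\Bigr)\subseteq\Nklt(X,D)\cup\Bs\Lambda.$$
\item[(b)] (Nadel vanishing.) Let $M$ be an integral divisor such that $M-D$ is ample, and let $x$ be an isolated point of $\Nklt(X,D)$. Then $K_X+M$ has a section that is nonzero at $x$ and vanishes at all the other points of $\Nklt(X,D)$.
\end{itemize}

\subsection{Successive minima of a linear system}\label{ssec: minima}
Let $V$ be a variety of dimension $d\ge1$ and let $W\ne0$ be a finite dimensional space of sections of a line bundle on $V$. For a smooth point $x\in V$ and an integer $a\ge0$, let $W_x(a)\subseteq W$ be the subspace of sections vanishing to order at least $a$ at $x$. Let $Z_x(a)\subseteq V$ be the common zero set of these sections. Thus $x\in Z_x(a)$ for $a\ge1$, the sets $Z_x(a)$ increase with $a$, and $Z_x(a)=V$ for $a$ large.

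For $1\le i\le d$ we set
$$\eps_i=\eps_i(W,x):=\max\bigl(\{0\}\cup\{a\ge1\mid\codim_xZ_x(a)\ge i\}\bigr),$$
and we put $\eps_i=0$ for $i>d$. Then $\eps_1\ge\dots\ge\eps_d\ge0$. These integers are a non-asymptotic version of the successive minima of \cite{AI}. They are close in spirit to the jumping values used by Demailly in \cite{De}.

The next lemma is the differentiation argument of \cite[\S2]{EKL}, in the form used in \cite{Na} and \cite{AI}. We include a proof, since we need it for incomplete systems on singular varieties.

\begin{lem}\label{lem: diff}
There is a dense open subset $U$ of the smooth locus of $V$ with the following property. Let $x\in U$, let $1\le b\le a$, and let $Z$ be a component of $Z_x(b)$ through $x$. Then every $s\in W_x(a)$ has multiplicity at least $a-b+1$ along $Z$.
\end{lem}

\begin{proof}
The smooth points $x$ with $W_x(a)\ne0$ form closed subsets of the smooth locus. These decrease with $a$ and have empty intersection, so only finitely many values of $a$ matter. Choose a smooth affine open set $U$ on which the line bundle and the tangent bundle are trivial, and on which the spaces $W_x(a)$ form a subbundle $\cW(a)$ of $W\otimes\cO_U$ for every $a$.

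We regard a section of $W\otimes\cO_U$ as a function $g(x,y)=\sum_kf_k(x)w_k(y)$ on $U\times U$, with $w_k\in W$. It is a section of $\cW(a)$ if and only if it vanishes to order at least $a$ along the diagonal. Hence differentiation along a vector field in the variable $x$ maps sections of $\cW(a)$ to sections of $\cW(a-1)$.

Let $\cZ(b)\subseteq U\times U$ be the common zero set of the sections of $\cW(b)$. Its fibre over $x$ is $Z_x(b)\cap U$. Let $\cZ$ be a component of $\cZ(b)$ containing the diagonal, and let $g$ be a section of $\cW(a)$. All the derivatives of $g$ in $x$ of order at most $a-b$ vanish on $\cZ$. The second projection $\cZ\to U$ is dominant, hence submersive at a general point of $\cZ$. At such a point the vector fields in $x$ span the normal space of $\cZ$. Therefore $g$ has multiplicity at least $a-b+1$ at a general point of $\cZ$, and by semicontinuity at every point of $\cZ$.

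Now remove from $U$ the points $x$ such that $(x,x)$ lies on a component of some $\cZ(b)$ that does not contain the diagonal. For the remaining $x$, the set $\{x\}\times(Z\cap U)$ lies in a component $\cZ$ as above. Every $s\in W_x(a)$ is of the form $g(x,\cdot)$ for a section $g$ of $\cW(a)$, and multiplicities do not decrease under restriction to $\{x\}\times U$. This proves the claim along $Z\cap U$, and hence along $Z$.
\end{proof}

\begin{cor}\label{cor: T}
Let $x\in U$. For each $0\le j\le d$ there is a subvariety $T_j\subseteq V$ of codimension $j$ through $x$ such that, for all $a\ge0$, every $s\in W_x(a)$ has multiplicity at least $a-\eps_{j+1}$ along $T_j$.
\end{cor}

\begin{proof}
Take $T_d=\{x\}$. For $j<d$ set $b=\eps_{j+1}+1$. By the definition of $\eps_{j+1}$, some component of $Z_x(b)$ through $x$ has codimension at most $j$. Choose $T_j$ inside it. The assertion is empty for $a<b$, and for $a\ge b$ it follows from Lemma \ref{lem: diff}.
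\end{proof}

\subsection{Counting sections}\label{ssec: count}
We keep the notation of \S\ref{ssec: minima}. The following bound is essentially due to Ambro and Ito \cite{AI}; see also \cite{FL}.

\begin{lem}\label{lem: count}
For $x\in U$ one has
$$\dim W\le\#\{\alpha\in\N^d\mid\alpha_i+\dots+\alpha_d\le\eps_i\ \text{ for }1\le i\le d\}.$$
\end{lem}

\begin{proof}
For $0\le j<d$, let $C_j$ be the tangent cone of $T_j$ at $x$. It is a cone of dimension $d-j$ in the tangent space of $V$. Choose general linear coordinates $z_1,\dots,z_d$ on this space, so that
\begin{equation}\label{eq: generic}
C_j\cap\{z_{j+1}=\dots=z_d=0\}=\{0\}\qquad\text{for all }j.
\end{equation}
Given $0\ne s\in W$, let $a$ be its order at $x$, let $f$ be its leading form, and let $z^\alpha$ be the lexicographically largest monomial of $f$, for $z_1>\dots>z_d$. By Gaussian elimination, exactly $\dim W$ exponents $\alpha$ arise in this way. Since $\alpha_1+\dots+\alpha_d=a$, it is enough to prove that
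\begin{equation}\label{eq: alpha}
\alpha_1+\dots+\alpha_j\ge\mu:=a-\eps_{j+1}\qquad\text{for }0\le j<d.
\end{equation}

By Corollary \ref{cor: T}, the partial derivatives of $s$ of order less than $\mu$ vanish on $T_j$. The corresponding derivatives of $f$ are their leading forms, or are zero. So $f$ has multiplicity at least $\mu$ at every point of $C_j$.

Choose integers $w_1>\dots>w_d>0$ such that $z^\alpha$ is the only monomial of $f$ of maximal $w$-weight. As the real parameter $t$ tends to $+\infty$, the forms
$$f_t(z):=t^{-w\cdot\alpha}f(t^{w_1}z_1,\dots,t^{w_d}z_d)$$
converge to a nonzero multiple of $z^\alpha$. By \eqref{eq: generic}, the projection of $C_j$ to the last $d-j$ coordinates is finite and surjective. So there is $q(t)\in C_j$ with $q_i(t)=t^{w_i}$ for $i>j$. By \eqref{eq: generic} and homogeneity, $q_i(t)=O(t^{w_{j+1}})$ for $i\le j$. Hence the points $p(t):=(t^{-w_i}q_i(t))_i$ converge to the point $p=(0,\dots,0,1,\dots,1)$, which has $j$ zero coordinates.

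The form $f_t$ has multiplicity at least $\mu$ at $p(t)$. Passing to the limit, $z^\alpha$ has multiplicity at least $\mu$ at $p$. This is \eqref{eq: alpha}.
\end{proof}

\section{Proofs of the main results}\label{sec: proofs}

\subsection{A gap between the minima}
We first show that a large linear system has a large gap between two minima whose indices differ by a factor of two. The notation is that of \S\ref{ssec: minima}.

\begin{prop}\label{prop: gap}
For every $x\in U$ there is $k\in\{1,\dots,d\}$ such that
$$\eps_k-\eps_{2k}\ge\frac{\bigl((d!)^2\dim W\bigr)^{1/d}}{2d}-\frac{d+1}4.$$
\end{prop}

\begin{proof}
Set $S=\eps_1+\dots+\eps_d$. Adding up the $d$ inequalities in Lemma \ref{lem: count}, we see that every $\alpha$ counted there satisfies
$$\alpha_1+2\alpha_2+\dots+d\alpha_d\le S.$$
The unit cubes $\alpha+[0,1)^d$ are therefore disjoint subsets of the simplex
$$\Bigl\{u\in\R_{\ge0}^d\Bigm|\sum_i iu_i\le S+\frac{d(d+1)}2\Bigr\}.$$
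Comparing volumes gives
\begin{equation}\label{eq: S}
\dim W\le\frac1{(d!)^2}\Bigl(S+\frac{d(d+1)}2\Bigr)^d.
\end{equation}
The sequence $\eps_i$ is non-increasing, so its terms of even index add up to at most $S/2$. Hence $\sum_{k=1}^d(\eps_k-\eps_{2k})\ge S/2$, and one of the summands is at least $S/(2d)$. We conclude by \eqref{eq: S}.
\end{proof}

\subsection{Cutting down a centre}
Let $X$, $L$ and $E$ be as in \S\ref{ssec: volume}, and let $\cB\supseteq\Supp E$ be a countable union of proper closed subsets of $X$. Given $t\ge0$, we call a subvariety $V\subseteq X$ a \emph{$t$-centre} if either $V=X$, or $V$ is an irreducible component of $\Nklt(X,D)$ for an effective $\Q$-divisor $D\sim_\Q t'L$ with $0\le t'\le t$.

\begin{prop}\label{prop: step}
Let $V\not\subseteq\cB$ be a $t$-centre of dimension $d\ge1$, and let $\gamma$ be a rational number with
$$\gamma>\frac{4d}{\bigl(d!\,\vol_{X|V}(L)\bigr)^{1/d}}.$$
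Then there is a subvariety $V'\subsetneq V$, not contained in $\cB$, which is a $\bigl(t+\gamma(d-\dim V')\bigr)$-centre.
\end{prop}

\begin{proof}
\emph{Step 1: an open subset of $V$.} If $V=X$, set $D=0$ and $V^\circ=X$.

Otherwise, let $D$ be as in the definition of a $t$-centre. We multiply $D$ by its log canonical threshold at the generic point of $V$, which is at most $1$. Then $(X,D)$ is log canonical at that point, and $V$ is still a component of $\Nklt(X,D)$. Take a log resolution $\rho\colon Y\to X$ and write $K_Y+\Delta=\rho^*(K_X+D)$. There is a component $F$ of $\Delta$ with coefficient $1$ such that $\rho(F)=V$.

By generic smoothness we can choose a dense open subset $F^\circ\subseteq F$, disjoint from the other components of $\Delta$, that maps smoothly onto an open subset $V^\circ$ of the smooth locus of $V$. After shrinking, $(X,D)$ is log canonical in a neighbourhood of $V^\circ$.

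\smallskip
\emph{Step 2: the linear system.} Let $m$ be large and divisible, and set $W=H^0(X|V,mL)$. By \eqref{eq: volume} and the choice of $\gamma$, we may assume that
$$\frac{\bigl((d!)^2\dim W\bigr)^{1/d}}{2d}-\frac{d+1}4>\frac{2m}\gamma.$$
Let $U\subseteq V$ be the open set given by Lemma \ref{lem: diff} for $W$, and choose $x\in(U\cap V^\circ)\setminus\cB$. By Proposition \ref{prop: gap} there is $k\in\{1,\dots,d\}$ such that
\begin{equation}\label{eq: mu}
\mu:=\eps_k-\eps_{2k}>\frac{2m}\gamma.
\end{equation}
In particular $\eps_k\ge1$, so the set $Z:=Z_x(\eps_k)$ satisfies
\begin{equation}\label{eq: codim}
\codim_xZ\ge k.
\end{equation}
Put $j=\min\{2k-1,d\}$, so that $\eps_{j+1}=\eps_{2k}$. By Corollary \ref{cor: T}, all the sections in $W_x(\eps_k)$ have multiplicity at least $\mu$ along a subvariety $T\ni x$ of codimension $j$ in $V$.

Let $\Lambda\subseteq|mL|$ be the linear system on $X$ given by the sections whose restriction to $V$ lies in $W_x(\eps_k)$. It is nonempty by \eqref{eq: codim}. Since it includes the sections that vanish on $V$, the last remark of \S\ref{ssec: volume} gives
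\begin{equation}\label{eq: Bs}
\Bs\Lambda\subseteq Z\cup\Supp E.
\end{equation}
Set $c=\gamma k/m$. Choose an integer $N>c$ and general members $B_1,\dots,B_N$ of $\Lambda$, and let
$$B:=\frac cN\sum_iB_i\sim_\Q\gamma kL,\qquad D':=(1-\delta)D+B,$$
where $\delta>0$ is a small rational number. By \eqref{eq: mu} we have
\begin{equation}\label{eq: cmu}
c\mu>2k>j.
\end{equation}

\smallskip
\emph{Step 3: $T\subseteq\Nklt(X,D')$ for $\delta$ small.} If $V=X$, then $B$ has multiplicity at least $c\mu$ along the subvariety $T$ of codimension $j$, and the claim follows from \eqref{eq: cmu}.

Assume $V\ne X$, and let $\widetilde T$ be a component of $F^\circ\cap\rho^{-1}(T)$. This set is nonempty because $x\in V^\circ$. Since $F^\circ\to V^\circ$ is smooth, $\widetilde T$ dominates $T$ and has codimension $j$ in $F$. Choose regular parameters $y_0,\dots,y_j$ of $Y$ at the generic point of $\widetilde T$, with $F=\{y_0=0\}$. Let $\nu$ be the monomial valuation with
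$$\nu(y_0)=\mu,\qquad\nu(y_1)=\dots=\nu(y_j)=1.$$
It is a divisorial valuation, and its centre on $X$ is $T$. As $\Delta=F$ near $\widetilde T$, the log discrepancy of $\nu$ with respect to $(X,D)$ is $(\mu+j)-\mu=j$.

If $s$ is a local equation of a member of $\Lambda$, then the restriction of $\rho^*s$ to $F$ has multiplicity at least $\mu$ along $\widetilde T$. Thus $\rho^*s\in(y_0)+(y_1,\dots,y_j)^\mu$, and $\nu(s)\ge\mu$. So the log discrepancy of $\nu$ with respect to $(X,D')$ is at most
$$j+\delta\,\nu(D)-c\mu.$$
By \eqref{eq: cmu} this is negative for $\delta$ small, which proves the claim.

\smallskip
\emph{Step 4: conclusion.} Near $x$ the variety $X$ is smooth and $(X,D)$ is log canonical, so $(X,(1-\delta)D)$ is klt. Also $x\notin\Supp E$. By \S\ref{ssec: nklt}(a) and \eqref{eq: Bs}, it follows that $\Nklt(X,D')\subseteq Z$ in a neighbourhood of $x$.

Let $V'$ be a component of $\Nklt(X,D')$ containing $T$. It passes through $x$, so $V'\not\subseteq\cB$ and $V'\subseteq Z$. By \eqref{eq: codim} we have $d-\dim V'\ge k$. Since $D'\sim_\Q t''L$ with $t''\le t+\gamma k$, the subvariety $V'$ has the required properties.
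\end{proof}

\begin{rem}
For $V=X$, the proposition says that every big $L$ has, for some $k\ge1$, a $t$-centre of codimension $k$ with $t\le4ek/\vol(L)^{1/n}$. This is optimal apart from the factor $4e$. Indeed, suppose that a $\Q$-divisor of degree $t$ on $\mathbb P^n$ has a component of codimension $k$ in its non-klt locus. Its restriction to a general $\mathbb P^k$ has an isolated non-klt point, and \S\ref{ssec: nklt}(b) gives $t\ge k$.
\end{rem}

\subsection{Non-vanishing}
Iterating Proposition \ref{prop: step} produces isolated non-klt points.

\begin{prop}\label{prop: point}
Let $0<c_1\le\dots\le c_n$ and assume that $v_d(L)\ge c_d^d$ for all $d$. Let $\cB$ be any countable union of proper closed subsets of $X$. Then there are a point $x\notin\cB$ and an effective $\Q$-divisor $D\sim_\Q tL$, with
$$t<4e\sum_{d=1}^n\frac1{c_d},$$
such that $x$ is an isolated point of $\Nklt(X,D)$.
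\end{prop}

\begin{proof}
Enlarging $\cB$, we may assume that it contains $\Supp E$ and that $\vol_{X|V}(L)\ge c_d^d$ for all $d\ge1$ and all $d$-dimensional $V\not\subseteq\cB$. Since $d!>(d/e)^d$, Proposition \ref{prop: step} applies to any centre $V\not\subseteq\cB$ of dimension $d$ with some $\gamma<4e/c_d$.

Starting from the $0$-centre $X$, we obtain centres of dimensions $n=d_0>d_1>\dots>d_l=0$, none of which is contained in $\cB$. The last one is a point $x$, and it is a $t$-centre with
$$t<4e\sum_{i=0}^{l-1}\frac{d_i-d_{i+1}}{c_{d_i}}\le4e\sum_{i=0}^{l-1}\ \sum_{d=d_{i+1}+1}^{d_i}\frac1{c_d}=4e\sum_{d=1}^n\frac1{c_d}.$$
The middle inequality holds because the $c_d$ are non-decreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We apply Proposition \ref{prop: point} $r$ times. This gives points $x_1,\dots,x_r$ and effective $\Q$-divisors $D_i\sim_\Q t_iL$, with $t_i<1/r$, such that $x_i$ is isolated in $\Nklt(X,D_i)$ and lies outside the supports of $E$, of $\lceil L\rceil-L$ and of $D_1,\dots,D_{i-1}$.

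For $1\le i\le r$ set $\tau_i=1-(t_1+\dots+t_i)>0$ and
$$G_i:=D_1+\dots+D_i+\tau_iE+(\lceil L\rceil-L).$$
By \eqref{eq: kodaira}, the divisor $\lceil L\rceil-G_i\sim_\Q\tau_iA$ is ample. Since $G_i=D_i$ near $x_i$, the point $x_i$ is isolated in $\Nklt(X,G_i)$. This locus also contains $x_1,\dots,x_{i-1}$, which are different from $x_i$. By \S\ref{ssec: nklt}(b), there is a section $s_i$ of $K_X+\lceil L\rceil$ that vanishes at $x_1,\dots,x_{i-1}$ and not at $x_i$. The sections $s_1,\dots,s_r$ are linearly independent.
\end{proof}

\subsection{Optimality}
The examples in part (ii) below come from simplices, like the example of Kannan and Lov\'asz in \cite{KL}.

\begin{proof}[Proof of Theorem \ref{thm: sharp}]
(i) The geometric means $c_d=(a_1\cdots a_d)^{1/d}$ are non-decreasing. Carleman's inequality \cite[Theorem 334]{HLP} states that
$$\sum_d(b_1\cdots b_d)^{1/d}\le e\sum_db_d$$
for nonnegative numbers $b_d$. Taking $b_d=1/a_d$, we get
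$$\sum_{d=1}^n\frac1{c_d}\le e\sigma\le\frac e{30}<\frac1{4e},$$
since $4e^2<30$. So Theorem \ref{thm: main} applies with $r=1$.

\smallskip
(ii) Consider the simplex
$$P=\Bigl\{u\in\R_{\ge0}^n\Bigm|\sum_i\frac{u_i}{a_i}\le1\Bigr\}.$$
Let $X$ be a smooth projective toric variety whose fan refines the normal fan of $P$. Let $L=\sum_\xi l_\xi D_\xi$, where $\xi$ runs over the primitive generators of the rays, $D_\xi$ is the corresponding invariant divisor, and $l_\xi=-\min_{u\in P}\langle u,\xi\rangle$. Then $L$ is nef and big, and it is integral if the $a_i$ are integers (see \cite[\S3.4]{Fu2}).

The space $H^0(X,K_X+\lceil L\rceil)$ is spanned by the characters $u\in\Z^n$ with $\langle u,\xi\rangle\ge1-\lceil l_\xi\rceil$ for all $\xi$. This condition is equivalent to $\langle u,\xi\rangle>-l_\xi$, so these are the interior lattice points of $P$. Such a point has $u_i\ge1$ for all $i$ and $\sum u_i/a_i<1$. Since $\sigma\ge1$, there is none.

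It remains to bound the degrees. Let $V$ be a $d$-dimensional subvariety that meets the torus, and let $z_1,\dots,z_n$ be the coordinates of the torus. Choose a smooth point $x$ of $V$ in the torus, and a set $I$ of $d$ indices such that the functions $z_i-z_i(x)$, $i\in I$, are local parameters of $V$ at $x$. Let $m>0$ be an integer such that all the $ma_i$ are integers. Then $mL$ is globally generated, and the polynomials
$$\bigl(z_i-z_i(x)\bigr)^{ma_i},\qquad i\in I,$$
are sections of $mL$. On $V$ they have $x$ as an isolated common zero, of multiplicity $\prod_{i\in I}ma_i$. Since $mL$ is globally generated, the rest of their common zero locus contributes nonnegatively to the intersection number \cite[Theorem 12.2]{Fu1}. Hence
$$L^d\cdot V\ge\prod_{i\in I}a_i\ge a_1\cdots a_d.$$
As $L$ is nef, this gives $v_d(L)\ge a_1\cdots a_d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: log}]
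The upper bound is Theorem \ref{thm: main} with $r=1$ and $c_d=4eH_nd$.

For the lower bound, apply Theorem \ref{thm: sharp}(ii) to $a_d=H_nd$, for which $\sigma=1$. We obtain a pair $(X,L)$ with $H^0(X,K_X+\lceil L\rceil)=0$ and
$$v_d(L)\ge H_n^d\,d!\ge(e^{-1}H_nd)^d\qquad\text{for all }d.$$
Hence $\lambda_n\ge e^{-1}H_n$.
\end{proof}

\end{document}
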